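\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{Number}[theorem]{\!\!}
\newenvironment{example}{\begin{Example}\rm}{\end{Example}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\rist}{rist}
\DeclareMathOperator{\con}{{\sf con}}
\newcommand{\vtx}[1]{\mathbf{#1}}
\newcommand{\Sclass}{\mathscr{S}}

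\title{Existence of scale groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
A non-discrete, compactly generated, topologically simple, totally disconnected, locally compact group is shown either to be locally pro-$p$ or to have an element with scale greater than~$1$, and hence a scale group as a subquotient. This is deduced from an alternative that holds in every compactly generated group. It is also shown that the Grigorchuk and Gupta-Sidki groups do not arise from end stabilisers in groups $2$-transitive on the boundary of a tree.
\end{abstract}
{\bf Classification:} Primary 22D05; Secondary 20E08, 20E18, 20D35, 20B07

\section{Introduction}
\label{sec:intro}

The subject of this article is the existence of \emph{scale groups} inside totally disconnected, locally compact (t.d.l.c.)~groups. In the terminology of Willis~\cite{Scale}, a scale group is a closed, vertex-transitive group of automorphisms of a locally finite regular tree that has a fixed end. Each element $x$ of a t.d.l.c.~group with scale $s(x^{-1})>1$ yields one as a subquotient. The groups about which this theory is silent are therefore the \emph{uniscalar} ones, in which every element normalises a compact open subgroup.

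Let $\Sclass$ be the class of non-discrete, compactly generated, topologically simple t.d.l.c.~groups. Whether $\Sclass$ contains a uniscalar group was asked in \cite[Problem~4.1]{W07}, and is the problem with which~\cite{Scale} ends. Versions of it appear in \cite[Question~3]{CRW}, which asks whether all contraction groups can be trivial, and in \cite[\S5]{CM}. A compactly generated uniscalar $p$-adic Lie group has a compact open normal subgroup~\cite{GWuni,Parreau}, but that fails for general t.d.l.c.~groups~\cite{KW,BhM}. The closest earlier work is that of Caprace, Reid and Willis~\cite{CRW}. They divide $\Sclass$ into five types and find a non-trivial contraction group for the two types that have a non-trivial centraliser lattice. The other three types are left open there.

The main result, Theorem~\ref{thm:simple}, solves the problem for all groups that are not locally pro-$p$, of whatever type. \emph{If $G\in\Sclass$ has no open pro-$p$ subgroup for any prime $p$, then some element of $G$ has scale greater than~$1$ and a contraction group that is not closed.} The reason is a form of self-replication: $G$ has a non-trivial compact locally normal subgroup $E$ such that every non-trivial compact locally normal subgroup contains a conjugate of $E$. It follows that a group in $\Sclass$ must be locally pro-$p$ if it is uniscalar, if its contraction groups are all closed, or if it has a hereditarily just infinite open subgroup. Table~\ref{tab:types} shows the effect on the question asked in~\cite{CRW}. The locally pro-$p$ case is not settled here.

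\begin{table}[ht]
\begin{center}
\small
\begin{tabular}{|l||c|c|}
\hline
Type, as in \cite[\S1.4]{CRW} & not locally pro-$p$ & locally pro-$p$\\
\hline
locally hereditarily just infinite & no such group (Cor.~\ref{cor:simple}) & open\\
atomic & no such group (Cor.~\ref{cor:simple}) & open\\
non-principal filter & yes (Thm.~\ref{thm:simple}) & open\\
weakly or locally decomposable & yes \cite{CRW} & yes \cite{CRW}\\
\hline
\end{tabular}
\end{center}
\caption{Must a group in $\Sclass$ have a non-trivial contraction group?}
\label{tab:types}
\end{table}

Behind this lies an alternative for all compactly generated groups, Theorem~\ref{thm:alternative}. It uses the \emph{height} of a profinite group, which is the least length of a normal series whose factors are products of pro-$p$ groups and finite simple groups. \emph{If $G$ is a closed, vertex-transitive group of automorphisms of a connected graph with finite valency $d$, then either a vertex stabiliser has height at most $(d+1)\log_2 d!$, or some element of $G$ has scale greater than~$1$.} Consequently every compactly generated uniscalar group is built from locally pro-$p$ and compact pieces, and the question in \cite[\S9]{CM} of whether uniscalar groups are elementary reduces to the locally pro-$p$ case.

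These results descend from the theorem of Thompson~\cite{Thompson} that a point stabiliser in a finite primitive group has a normal $p$-subgroup with index bounded in terms of a subdegree, and from Wielandt's treatment of it by subnormal subgroups~\cite{Wie71}. Such arguments begin with a non-trivial normal $p$-subgroup or component, and they extend to profinite stabilisers once one is given, see \cite[Proposition~2.1.2]{BM} and \cite[\S1.6]{CRW}. A profinite group need have neither, and the new step is to exploit their absence. Lemma~\ref{lem:finite} shows that the subnormal subgroups meeting a given coset have a non-trivial subgroup in common, unless the coset lies in the Fitting subgroup of the quotient. For a non-abelian simple quotient this goes back to Wielandt~\cite{Wie39}. The lemma attaches a definite subgroup to a finite amount of information, so that only finitely many conjugacy classes of subgroups arise. The pigeonhole principle then conjugates one of them properly into itself.

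The article is arranged as follows. Section~\ref{sec:height} defines the height and relates it to the scale. The lemma on cosets is proved in Section~\ref{sec:cosets} and the alternative in Section~\ref{sec:cg}. Section~\ref{sec:simple} treats simple groups and primitive permutation groups. Section~\ref{sec:ends}, which is independent of the others, answers Question~5.4 of~\cite{Scale} in the negative for both the Grigorchuk and the Gupta-Sidki groups.

Subgroups of profinite groups are understood to be closed, and a subgroup is \emph{subnormal} if it is reached by a finite chain of closed subgroups, each normal in the next. A subgroup of a t.d.l.c.~group is \emph{locally normal} if its normaliser is open. A group is \emph{locally pro-$p$} if it has an open pro-$p$ subgroup. The Fitting subgroup of a finite group $N$ is $\Fit(N)$, and $O^p(A)$ is the smallest normal subgroup of $A$ with pro-$p$ quotient. The following facts about a finite group are used freely, see \cite[Chapters~2 and~9]{Isaacs}. Intersections and images of subnormal subgroups are subnormal. A subnormal nilpotent subgroup lies in the Fitting subgroup. A Sylow subgroup meets each subnormal subgroup in a Sylow subgroup. Distinct non-abelian simple subnormal subgroups centralise each other and the Fitting subgroup.

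The letters $p$ and $\ell$ denote primes, and vertices are written in bold.

\section{Height and the scale}
\label{sec:height}

This section defines the height, and shows that an element which conjugates a compact subgroup to a lower term of its height series has non-trivial scale.

\subsection{The height of a profinite group}

Let $\mathfrak{F}$ be the class of finite groups that are the direct product of a nilpotent group and some non-abelian simple groups.

\begin{definition}
For a profinite group $A$, let $A^*$ be the intersection of the open normal subgroups with quotient in $\mathfrak{F}$. Put $A^{(0)}=A$ and $A^{(k+1)}=(A^{(k)})^*$. The \emph{height} of $A$ is the least $k$ such that $A^{(k)}=1$, and is infinite if there is no such $k$.
\end{definition}
Each $A^{(k)}$ is characteristic in $A$. For prosoluble groups the height is the Fitting height. The properties that follow are standard for residuals of this kind, compare \cite[Chapter~II]{DH}.

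\begin{lemma}
\label{lem:height}
Let $A$ be a profinite group and $k\geq0$.
\begin{enumerate}
\item\label{h:image} If $\pi$ is a continuous homomorphism from $A$ onto a profinite group, then $\pi(A^{(k)})=\pi(A)^{(k)}$.
\item\label{h:sub} If $B$ is subnormal in $A$, then $B^{(k)}$ is subnormal in $A^{(k)}$.
\item\label{h:join} If $A=BC$ with $B$ subnormal and $C$ normal, then $A^{(k)}=B^{(k)}C^{(k)}$.
\item\label{h:small} A finite group of order $n$ has height at most $\log_2n$. Hence each open subgroup of $A$ contains $A^{(j)}$ for all large $j$.
\item\label{h:one} $A^*=1$ if and only if $A$ is a direct product of pro-$p$ groups, one for each $p$, and of non-abelian finite simple groups.
\end{enumerate}
\end{lemma}
\begin{proof}
A normal subgroup of a member of $\mathfrak{F}$ is the product of a normal subgroup of the nilpotent part and some of the simple factors. Hence $\mathfrak{F}$ is closed under normal subgroups and quotients. It is closed under subdirect products, because a subdirect product of non-abelian simple groups is a direct product of such groups and shares no non-trivial quotient with a nilpotent group. By the facts recalled in the introduction, a product of two normal subgroups belonging to $\mathfrak{F}$ also belongs to $\mathfrak{F}$.

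Applied to finite quotients, these closure properties give \ref{h:image} and \ref{h:sub}, and also \ref{h:join} when $k=1$ and $B$ is normal. In general let $B=B_0\trianglelefteq\dots\trianglelefteq B_n=A$. Then $B_{i+1}=B_i(B_{i+1}\cap C)$, so that $B_{i+1}^*=B_i^*(B_{i+1}\cap C)^*\leq B_i^*C^*$. Hence $A^*=B^*C^*$, and \ref{h:join} follows by induction on $k$. Part~\ref{h:small} holds because a non-trivial finite group has a simple quotient, and \ref{h:one} follows by taking inverse limits.
\end{proof}

\begin{lemma}
\label{lem:radical}
A profinite group $A$ has, for each $k\geq0$, a normal subgroup $R_k(A)$ of height at most $k$ that contains every subnormal subgroup of height at most $k$.

If $R_{k+1}(A)=R_k(A)$, then $R_k(A)$ contains every subnormal subgroup of finite height, and $A/R_k(A)$ has no non-trivial pronilpotent normal subgroup.
\end{lemma}
\begin{proof}
Let $R_k(A)$ be the closed subgroup generated by the normal subgroups of height at most $k$. Its image in each finite quotient has height at most $k$ by Lemma~\ref{lem:height}.\ref{h:join}, and hence so does $R_k(A)$. It is characteristic, and so $R_k(B)\leq R_k(A)$ whenever $B$ is subnormal in $A$. This proves the first claim.

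Suppose that $R_{k+1}(A)=R_k(A)$. If a subnormal subgroup $B$ had finite height greater than $k$, then some $B^{(j)}$ would have height $k+1$ and would be subnormal in $R_k(A)$, contrary to Lemma~\ref{lem:height}.\ref{h:sub}. Finally, if $B/R_k(A)$ is a pronilpotent normal subgroup, then $B^*\leq R_k(A)$. Hence $B$ has finite height and equals $R_k(A)$.
\end{proof}

\begin{lemma}
\label{lem:locnorm}
Let $C$ be a compact locally normal subgroup of a t.d.l.c.~group $G$.
\begin{enumerate}
\item\label{l:sn} If $A\leq G$ is compact and $A\cap C$ is open in $C$, then $C^{(j)}$ is subnormal in $A$ for all large $j$.
\item\label{l:factors} If $C^*=1$, then the factors of $C$ in Lemma~\ref{lem:height}.\ref{h:one} are locally normal.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{l:sn}. Choose an open normal subgroup $A_0$ of $A$ that normalises $C$. For large $j$, the group $C^{(j)}$ lies in $A_0$ and is normal in it.

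\ref{l:factors}. The pro-$p$ factors are characteristic in $C$. Given a non-abelian simple factor $S$, choose a compact open subgroup $L$ that normalises $C$, is normalised by $C$, and does not contain $S$. Then $L$ permutes the non-abelian simple factors and acts trivially on $C/(C\cap L)$. The image of $S$ in this quotient is non-abelian, and so is not the image of any other factor. Hence $L$ normalises $S$.
\end{proof}

\subsection{Elements that lower a compact subgroup}

\begin{numba}
\label{num:scale}
Let $x$ belong to the t.d.l.c.~group $G$. Its \emph{scale} $s(x)$ is the least value of $[xVx^{-1}:xVx^{-1}\cap V]$ over compact open subgroups $V$, and its \emph{contraction group} is $\con(x)=\{g\in G\mid x^ngx^{-n}\to1\}$. The scale is continuous and satisfies $s(x^n)=s(x)^n$ for $n\geq0$, see~\cite{W94}. Let $V$ be tidy for $x$, and put
$$
V_-=\bigcap_{n\geq0}x^{-n}Vx^n\quad\mbox{and}\quad V_{--}=\bigcup_{n\geq0}x^{-n}V_-x^n.
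$$
Then $\con(x)\leq V_{--}$, and $q:=s(x^{-1})$ equals $[V_-:xV_-x^{-1}]$. If $q>1$, the tree representation theorem, \cite[Theorem~4.1]{BW} and \cite[Theorem~4.1]{Scale}, gives a continuous homomorphism $\rho:V_{--}\rtimes\langle x\rangle\to\Isom(T_{q+1})_\omega$. Its kernel is compact, its image $P$ is a scale group, and $\rho(x)$ is a translation away from the end $\omega$.

The elliptic elements of $P$ act transitively on the ends other than $\omega$, by \cite[Proposition~2.4]{Scale}. Call $P$ \emph{virtually regular} if this action has finite point stabilisers.
\end{numba}

\begin{lemma}
\label{lem:contraction}
If $\con(x)$ is closed, then its compact subgroups have finite height.
\end{lemma}
\begin{proof}
Gl\"ockner and Willis~\cite{GW} show that a t.d.l.c.~group with a contracting automorphism has a finite series of closed subgroups, each normal in the next, in which every factor is abelian or is a restricted product $F^{(-\mathbb{N})}\times F^{\mathbb{N}}$ with $F$ a finite simple group. A compact subgroup of such a factor is abelian or embeds in a direct power of $F$, and so has finite height by Lemma~\ref{lem:height}.\ref{h:image} and~\ref{h:small}. Now apply Lemma~\ref{lem:height}.\ref{h:image} to each factor in turn.
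\end{proof}

\begin{definition}
The element $x\in G$ \emph{lowers} the compact subgroup $E\leq G$ if $E\ne1$ and $xEx^{-1}$ is a subnormal subgroup of $E^*$.
\end{definition}

\begin{example}
Let $P\leq\Isom(T_6)_\omega$ be the scale group whose local permutations are arbitrary elements of $\Alt(5)$, see \cite[\S2.3]{Scale}. The elements of $P$ that move only descendants of a vertex $\vtx{v}$ form an iterated wreath product $E$, and $E^*$ is the direct product of five copies of $E$. A translation sending $\vtx{v}$ to one of its children conjugates $E$ onto one of these copies, and so lowers $E$.
\end{example}

\begin{proposition}
\label{prop:lower}
Suppose that $x$ lowers $E$. Then:
\begin{enumerate}
\item\label{p:con} $E$ has infinite height and lies in $\con(x)$, and $\con(x)$ is not closed;
\item\label{p:scale} $s(x^{-1})>1$;
\item\label{p:reg} for every subgroup tidy for $x$, the scale group $P$ of paragraph~\ref{num:scale} is not virtually regular.
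\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:height}.\ref{h:sub} and induction,
\begin{equation}
\label{eq:lower}
x^nEx^{-n}\mbox{ is subnormal in }E^{(n)}\mbox{ for every }n\geq0.
\end{equation}
Hence $E$ has infinite height, and $E\leq\con(x)$ by Lemma~\ref{lem:height}.\ref{h:small}. Lemma~\ref{lem:contraction} completes the proof of~\ref{p:con}.

No compact subgroup $C$ contains all the groups $E_n=x^{-n}Ex^n$, $n\geq0$. Suppose that one does, and let $C_0$ be open and normal in $C$. By~\eqref{eq:lower}, $E\leq E_n^{(n)}$, and $E_n^{(n)}\leq C_0$ once $n\geq[C:C_0]$. Since $C_0$ is arbitrary, $E=1$, a contradiction. Now each $E_n$ lies in $V_{--}$, which is therefore not compact. Hence $xV_-x^{-1}\ne V_-$ and \ref{p:scale} holds.

The kernel of $\rho$ is compact and normalised by $x$, and so does not contain $E$. Hence $y=\rho(x)$ lowers $\rho(E)$, and the contraction group of $y$ in $P$ is not closed. Let $O$ be the stabiliser in $P$ of a vertex on the axis of $y$. The groups $y^nOy^{-n}$ decrease to the group $F$ of elliptic elements fixing the attracting end of $y$. Suppose that $F$ is finite. Choose a compact open subgroup $O'$ of $P$ such that $O'(yO'y^{-1})\cap F=\{1\}$, and then $n$ such that $y^nOy^{-n}\subseteq O'F$. Put $O''=O'\cap y^nOy^{-n}$. If $u\in O''$, then $yuy^{-1}=of$ with $o\in O'$ and $f\in F$, and the choice of $O'$ forces $f=1$. Thus $yO''y^{-1}\leq O''$, and $\bigcap_{k\geq0}y^kO''y^{-k}\leq O'\cap F=1$. The contraction group of $y$ therefore contains $O''$, and so is open and closed. This contradiction proves~\ref{p:reg}.
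\end{proof}

\section{Subnormal subgroups meeting a coset}
\label{sec:cosets}

Only finite and profinite groups appear in this section.

\begin{lemma}
\label{lem:finite}
Let $N$ be a finite group, $K\trianglelefteq N$, and $t$ an element of $N/K$ outside $\Fit(N/K)$. Then the intersection of all subnormal subgroups of $N$ that meet the coset $t$ is not contained in $K$.
\end{lemma}
\begin{proof}
Some power of $t$ has prime power order and lies outside $\Fit(N/K)$. A subgroup that meets $t$ meets its powers, and so it may be supposed that the order of $t$ is a power of the prime $\ell$.

Let $J$ be the preimage of $\langle t\rangle$ in $N$ and let $D$ be a Sylow $\ell$-subgroup of $J$. Then $D_0=D\cap K$ is a Sylow $\ell$-subgroup of $K$, and $D/D_0\cong\langle t\rangle$. Let $H$ be the normaliser of $D_0$ in $N$. Then $D\leq H$, and $N=HK$ by the Frattini argument. Let $Y$ be the smallest subnormal subgroup of $H$ containing $D$. The image of $Y$ in $N/K$ is subnormal and contains $t$, and so is not an $\ell$-group. Hence $O^\ell(Y)\not\leq K$.

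It remains to see that $O^\ell(Y)\leq A$ whenever $A$ is subnormal in $N$ and meets $t$. The group $A\cap J$ is subnormal in $J$ and maps onto $\langle t\rangle$. Its Sylow $\ell$-subgroup $A\cap D$ therefore maps onto $\langle t\rangle$ too, whence $D=(A\cap D)D_0$. Since $A\cap H$ is subnormal in $H$ and $D_0$ is normal in $H$, the group $(A\cap H)D_0$ is subnormal in $H$. It contains $D$, and so contains $Y$. Finally, $A\cap H$ is subnormal in $(A\cap H)D_0$ with index a power of $\ell$, and hence contains all elements of that group whose order is prime to $\ell$. Those lying in $Y$ generate $O^\ell(Y)$.
\end{proof}

\begin{proposition}
\label{prop:coset}
Let $N$ be a profinite group, $K$ an open normal subgroup, and $t$ an element of $N/K$ outside $\Fit(N/K)$. Let $E_t$ be the intersection of all subnormal subgroups of $N$ that meet $t$. Then $E_t$ is subnormal in $N$, is normalised by $K$, and is not contained in $K$.
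\end{proposition}
\begin{proof}
The family $\mathcal{A}$ of subgroups being intersected is invariant under conjugation by $K$, and so $K$ normalises $E_t$. For each open normal subgroup $L$ of $N$ contained in $K$, put $Y_L=\bigcap_{A\in\mathcal{A}}AL$. This is an intersection of finitely many subnormal subgroups, and so is subnormal. Lemma~\ref{lem:finite}, applied to $N/L$, shows that $Y_L\not\leq K$.

The groups $Y_L$ decrease with $L$ and have intersection $E_t$. There are only finitely many groups $Y_LK$, and by compactness $E_tK$ is the least of them. Hence $E_tK$ is subnormal and is not equal to $K$. Since $E_t$ is normal in $E_tK$, the claims follow.
\end{proof}

\begin{corollary}
\label{cor:finitefamily}
Let $N$ be a profinite group with no non-trivial pronilpotent normal subgroup, and let $M$ be an open normal subgroup. There is a finite set $\mathcal{D}$ of non-trivial subnormal subgroups of $N$, each with open normaliser, such that every subnormal subgroup not contained in $M$ contains a member of $\mathcal{D}$.
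\end{corollary}
\begin{proof}
For each open normal subgroup $K$, let $F_K$ be the preimage of $\Fit(N/K)$. The groups $F_K$ decrease with $K$. Their intersection is pronilpotent and normal, and so is trivial. By compactness there is $K$ with $F_K\leq M$. Take $\mathcal{D}$ to be the set of groups $E_t$ with $t\in N/K$ outside $M/K$.
\end{proof}

\section{Compactly generated groups}
\label{sec:cg}

Let $G$ be a compactly generated t.d.l.c.~group and $U$ a compact open subgroup. Then $G/U$ is the vertex set of a connected, locally finite graph on which $G$ acts by automorphisms, see~\cite{KM}. The kernel of the action is the normal core of $U$, and the quotient by this kernel is a closed subgroup of the automorphism group of the graph. Up to a compact normal subgroup, therefore, every compactly generated group has the form described next.

\subsection{Moving subnormal subgroups along a graph}

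\begin{numba}
\label{num:graph}
Let $X$ be a connected graph with finite valency $d$ and let $G\leq\Aut(X)$ be closed and vertex-transitive. Write $N_\vtx{v}$ and $M_\vtx{v}$ for the pointwise stabilisers of the balls about $\vtx{v}$ of radius $1$ and $2$. These are open normal subgroups of $G_\vtx{v}$, with $[G_\vtx{v}:N_\vtx{v}]\leq d!$ and $[N_\vtx{v}:M_\vtx{v}]\leq(d!)^d$.

If $\vtx{v}$ and $\vtx{w}$ are adjacent, then $M_\vtx{v}\leq N_\vtx{w}\leq G_\vtx{v}$, and so $N_\vtx{v}\cap N_\vtx{w}$ is normal in $N_\vtx{w}$. Hence a subnormal subgroup of $N_\vtx{v}$ that lies in $M_\vtx{v}$ is subnormal in $N_\vtx{w}$.
\end{numba}

The next two results follow the pattern of the Thompson-Wielandt argument.

\begin{lemma}
\label{lem:walk}
Let $k\geq0$ and let $A$ be a subnormal subgroup of $N_\vtx{v}$ with $A^{(k)}\ne1$. Then there are a vertex $\vtx{w}$ and a subnormal subgroup $B$ of $N_\vtx{w}$ such that
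$$
B^{(k)}=A^{(k)}\quad\mbox{and}\quad B\not\leq M_\vtx{w}R_k(N_\vtx{w}).
$$
\end{lemma}
\begin{proof}
Suppose not. Let $Y$ be the set of vertices $\vtx{w}$ for which $N_\vtx{w}$ has a subnormal subgroup $B$ with $B^{(k)}=A^{(k)}$. Then $\vtx{v}\in Y$.

Consider such $\vtx{w}$ and $B$, and put $R=R_k(N_\vtx{w})$. By supposition $B\leq M_\vtx{w}R$, and so $BR=B'R$ with $B'=BR\cap M_\vtx{w}$. The group $B'$ is subnormal in $N_\vtx{w}$, and Lemma~\ref{lem:height}.\ref{h:join} gives
$$
(B')^{(k)}=(B'R)^{(k)}=(BR)^{(k)}=B^{(k)}.
$$
By paragraph~\ref{num:graph}, $B'$ is subnormal in $N_\vtx{u}$ for each neighbour $\vtx{u}$ of $\vtx{w}$. Thus all neighbours of $\vtx{w}$ belong to $Y$. Since $X$ is connected, $Y$ contains every vertex. Then $A^{(k)}$ fixes every vertex, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:stable}
There is $k\leq d\log_2d!$ such that $R_{k+1}(N_\vtx{v})=R_k(N_\vtx{v})$ for every vertex $\vtx{v}$.
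\end{proposition}
\begin{proof}
The groups $M_\vtx{v}R_k(N_\vtx{v})$, $k\geq0$, form an increasing chain between $M_\vtx{v}$ and $N_\vtx{v}$. Hence there is $k\leq\log_2[N_\vtx{v}:M_\vtx{v}]$ such that $R_{k+1}(N_\vtx{v})\leq M_\vtx{v}R_k(N_\vtx{v})$. By transitivity this holds at every vertex.

Put $A=R_{k+1}(N_\vtx{v})$. If $A^{(k)}\ne1$, then the group $B$ given by Lemma~\ref{lem:walk} has height $k+1$. It therefore lies in $R_{k+1}(N_\vtx{w})\leq M_\vtx{w}R_k(N_\vtx{w})$, a contradiction. Hence $A$ has height at most $k$.
\end{proof}

\subsection{The alternative}

Write $A\preceq B$ if some $G$-conjugate of $A$ is a subnormal subgroup of $B$. This relation is transitive.

\begin{theorem}
\label{thm:coinitial}
Let $G$ be as in paragraph~\ref{num:graph}. There is a finite set $\mathcal{E}$ of compact locally normal subgroups of infinite height such that, for every compact locally normal subgroup $A$ of infinite height, $E\preceq A$ for some $E\in\mathcal{E}$.
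\end{theorem}
\begin{proof}
Fix $\vtx{v}$, let $k$ be as in Proposition~\ref{prop:stable}, and put $N=N_\vtx{v}$, $M=M_\vtx{v}$ and $R=R_k(N)$. By Lemma~\ref{lem:radical}, Corollary~\ref{cor:finitefamily} applies to $N/R$ and its subgroup $MR/R$. Let $D_1,\dots,D_n$ be the preimages in $N$ of the groups that it supplies. Each $D_i$ is locally normal, is subnormal in $N$, and properly contains $R$. By Lemma~\ref{lem:radical} it has infinite height. Put $\mathcal{E}=\{D_1^{(k)},\dots,D_n^{(k)}\}$.

Let $A$ be a compact locally normal subgroup of infinite height. By Lemma~\ref{lem:locnorm}.\ref{l:sn}, some $A^{(j)}$ is subnormal in $N$. Apply Lemma~\ref{lem:walk} to $A^{(j)}$, and conjugate by an element of $G$ that sends $\vtx{w}$ to $\vtx{v}$. This gives a subnormal subgroup $B$ of $N$, not contained in $MR$, such that $B^{(k)}$ is conjugate to $A^{(j+k)}$. Then $BR$ contains some $D_i$, which is subnormal in it. By Lemma~\ref{lem:height}.\ref{h:sub} and~\ref{h:join}, $D_i^{(k)}$ is subnormal in $(BR)^{(k)}=B^{(k)}$. Hence $D_i^{(k)}\preceq A$.
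\end{proof}

\begin{theorem}
\label{thm:alternative}
Let $G$ be a closed, vertex-transitive group of automorphisms of a connected graph with finite valency $d$. Exactly one of the following holds.
\begin{enumerate}
\item\label{a:finite} The vertex stabilisers have height at most $(d+1)\log_2d!$.
\item\label{a:lower} Some $x\in G$ lowers a compact locally normal subgroup. In particular $s(x^{-1})>1$, the group $\con(x)$ is not closed, and the scale groups associated with $x$ are not virtually regular.
\end{enumerate}
\end{theorem}
\begin{proof}
If $G_\vtx{v}$ has finite height, then so does $N_\vtx{v}$. The height of $N_\vtx{v}$ is then at most $d\log_2d!$, by Proposition~\ref{prop:stable} and Lemma~\ref{lem:radical}. The quotient $G_\vtx{v}/N_\vtx{v}$ has height at most $\log_2d!$, and \ref{a:finite} follows.

If $G_\vtx{v}$ has infinite height, then the set $\mathcal{E}$ in Theorem~\ref{thm:coinitial} is not empty. For each $E\in\mathcal{E}$, the group $E^*$ is locally normal and has infinite height. Hence there is a sequence $E_0,E_1,\dots$ in $\mathcal{E}$ with $E_{i+1}\preceq E_i^*$ for every $i$. Since $\mathcal{E}$ is finite, $E_i=E_j$ for some $i<j$. Then $E_i\preceq E_i^*$, which says that some $x$ lowers $E_i$. The rest of \ref{a:lower} is Proposition~\ref{prop:lower}.

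A subgroup that is lowered has infinite height. If it is locally normal, then $G_\vtx{v}$ has infinite height by Lemma~\ref{lem:locnorm}.\ref{l:sn}. Thus the two cases exclude each other.
\end{proof}

\subsection{Groups of finite height}

The first case of the alternative supplies locally normal subgroups that are finite or pro-$p$. The next lemma describes their effect. For simple groups its conclusions are known, see \cite[Theorem~4.8]{BEW} and \cite[\S\S1.2, 1.5, 1.6]{CRW}. A proof is included because groups that are not simple are needed as well.

\begin{lemma}
\label{lem:generate}
Suppose that the t.d.l.c.~group $G$ is generated by a compact open subgroup $U$ and compact locally normal subgroups $B_1,\dots,B_n$.
\begin{enumerate}
\item\label{g:p} If every $B_i$ is pro-$p$, then $U$ has an open subgroup $K$ with $O^p(K)\trianglelefteq G$.
\item\label{g:fin} If every $B_i$ is finite, then $U$ has an open subgroup that is normal in $G$.
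\item\label{g:meet} Suppose that $G$ has no non-trivial abelian compact locally normal subgroup. If $A\trianglelefteq U$ is closed and meets every $B_i$ trivially, then $A$ has an open subgroup that is normal in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $B_i$ has finitely many $U$-conjugates, and so it may be supposed that $U$ permutes the $B_i$. Let $V$ be an open normal subgroup of $U$ that normalises every $B_i$. Let $D_i$ be the largest normal subgroup of $B_i$ contained in $V$. It is open in $B_i$ and is normalised by $V$. The elements of $V$ that act trivially on every $B_i/D_i$ form an open normal subgroup $K$ of $U$, and $B_i$ normalises $KD_i$.

\ref{g:p}. Since $KD_i/K$ is a $p$-group, $O^p(KD_i)=O^p(K)$. Hence $O^p(K)$ is normalised by $U$ and by every $B_i$.

\ref{g:fin}. Choose $V$ to meet every $B_i$ trivially. Then $K$ centralises every $B_i$.

\ref{g:meet}. The groups $A\cap K$ and $D_i$ normalise each other and meet trivially, and so they commute. For $a\in A\cap K$ and $b\in B_i$, the commutator $[a,b]$ thus lies in $D_i$ and centralises it. The centre of $D_i$ is locally normal and hence trivial. Therefore $A\cap K$ centralises every $B_i$.
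\end{proof}

\begin{corollary}
\label{cor:series}
Let $G$ be a compactly generated uniscalar t.d.l.c.~group. Then $G$ has a finite series of closed normal subgroups in which every factor $H$ has the following property for some prime $p$: each compactly generated closed subgroup of $H$ has a compact normal subgroup with locally pro-$p$ quotient.
\end{corollary}
\begin{proof}
Quotients of uniscalar groups are uniscalar. After factoring out a compact normal subgroup, $G$ is as in paragraph~\ref{num:graph}. By Theorem~\ref{thm:alternative}, $U=G_\vtx{v}$ has finite height $h$. Only primes up to $d$ divide the orders of the finite quotients of $U$. We argue by induction on $h$, using just these two properties of $U$. If $h=0$, then $G$ is discrete.

Otherwise, by Lemmas~\ref{lem:height}.\ref{h:one} and~\ref{lem:locnorm}.\ref{l:factors}, $U^{(h-1)}$ is the product of finitely many locally normal pro-$p$ groups and a family of finite locally normal subgroups. Let $H$ be the closed normal subgroup generated by one of the pro-$p$ groups, $B$ say. A compactly generated closed subgroup of $H$ lies in the open subgroup generated by $U$ and finitely many conjugates of $B$. Hence $H$ has the stated property, by Lemma~\ref{lem:generate}.\ref{g:p}. Pass to $G/H$ and repeat for the other primes, and then for the family of finite subgroups, using Lemma~\ref{lem:generate}.\ref{g:fin}. In the resulting quotient the image of $U$ has height less than $h$.
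\end{proof}

Wesolek's class of \emph{elementary} groups~\cite{Wesolek} contains the second countable profinite and discrete groups, and is closed under extensions and countable increasing unions of open subgroups. Since closed subgroups and quotients of uniscalar groups are uniscalar, Corollary~\ref{cor:series} yields the following.

\begin{corollary}
A second countable uniscalar t.d.l.c.~group that is not elementary has a subquotient that is compactly generated, locally pro-$p$ for some $p$, uniscalar and not elementary. \hfill$\Box$
\end{corollary}

\section{Simple groups and primitive groups}
\label{sec:simple}

A group in $\Sclass$ is not compact, and so has no non-trivial compact normal subgroup. It therefore has the form described in paragraph~\ref{num:graph}.

\begin{lemma}
\label{lem:simple}
Suppose that $G\in\Sclass$ is not locally pro-$p$ for any $p$, and let $A$ and $B$ be non-trivial compact locally normal subgroups. Then $B$ has infinite height, and some conjugate of $B$ meets $A$ non-trivially.
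\end{lemma}
\begin{proof}
Let $U$ be any compact open subgroup. The conjugates of $B$ generate a dense subgroup, and so together with $U$ they generate $G$. Finitely many of them suffice because $G$ is compactly generated. By Lemma~\ref{lem:generate}.\ref{g:p} and~\ref{g:fin}, $B$ is neither pro-$p$ nor finite.

This applies to every non-trivial compact locally normal subgroup. If $B$ had finite height $h$, then $B^{(h-1)}$ would contain such a subgroup that is pro-$p$ or finite, by Lemma~\ref{lem:locnorm}.\ref{l:factors}. Hence $B$ has infinite height, and in particular is not abelian.

Now choose $U$ to contain and normalise $A$. If every conjugate of $B$ met $A$ trivially, then an open subgroup of $A$ would be normal in $G$, by Lemma~\ref{lem:generate}.\ref{g:meet}. That is impossible because $A$ is infinite and compact.
\end{proof}

\begin{theorem}
\label{thm:simple}
Let $G$ be a non-discrete, compactly generated, topologically simple t.d.l.c.~group that is not locally pro-$p$ for any prime $p$. Then $G$ has a non-trivial compact locally normal subgroup $E$ such that:
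\begin{enumerate}
\item\label{s:E} every non-trivial compact locally normal subgroup of $G$ has a subnormal subgroup conjugate to $E$;
\item\label{s:x} some $x\in G$ lowers $E$.
\end{enumerate}
For this $x$, the scale $s(x^{-1})$ is greater than~$1$, the contraction group $\con(x)$ contains $E$ and is not closed, and the associated scale groups are not virtually regular.
\end{theorem}
\begin{proof}
Let $A$ and $B$ be non-trivial compact locally normal subgroups. By Lemma~\ref{lem:simple}, there is $g\in G$ such that $C=A\cap gBg^{-1}$ has infinite height. By Lemma~\ref{lem:locnorm}.\ref{l:sn}, $C^{(j)}\preceq A$ and $C^{(j)}\preceq B$ for large $j$. Repeating this gives a non-trivial compact locally normal subgroup $E$ with $E\preceq E'$ for every $E'$ in the finite set $\mathcal{E}$ of Theorem~\ref{thm:coinitial}. That theorem and Lemma~\ref{lem:simple} now give~\ref{s:E}. Applying \ref{s:E} to $E^*$ gives~\ref{s:x}, and the remaining claims follow from Proposition~\ref{prop:lower}.
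\end{proof}

Conjecture~5.7 of~\cite{Scale} predicts that the scale groups arising from a group in $\Sclass$ are never virtually regular. The theorem gives this conclusion for the element $x$, and makes no claim about other elements.

\begin{corollary}
\label{cor:simple}
A group $G\in\Sclass$ is locally pro-$p$ for some $p$ if it has any one of the following properties.
\begin{enumerate}
\item\label{c:uni} $G$ is uniscalar.
\item\label{c:conj} $G$ has a dense conjugacy class.
\item\label{c:closed} Every contraction group in $G$ is closed.
\item\label{c:least} $G$ has a non-trivial compact locally normal subgroup $A$ such that every non-trivial compact locally normal subgroup contains an open subgroup of $A$.
\end{enumerate}
\end{corollary}
Property~\ref{c:least} holds precisely for the locally hereditarily just infinite and atomic types of~\cite{CRW}. Thus the hereditarily just infinite profinite groups that are not virtually pro-$p$, first constructed by Wilson~\cite{Wilson}, are never open in a member of $\Sclass$.\medskip

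\begin{proof}
Suppose that $G$ is not locally pro-$p$, and let $E$ and $x$ be as in Theorem~\ref{thm:simple}. Then \ref{c:uni} and \ref{c:closed} fail. So does \ref{c:conj}, because the scale is continuous, invariant under conjugation, and not constant.

Suppose that \ref{c:least} holds. After conjugating, $E\leq A$, and so $E$ is open in $A$. Each conjugate of $E$ then contains an open subgroup of $E$, that is, $E$ is commensurated. The map
$$
g\mapsto[E:E\cap gEg^{-1}]\,/\,[gEg^{-1}:E\cap gEg^{-1}]
$$
is a homomorphism to $\mathbb{Q}^\times$ that is trivial on the open normaliser of $E$. Its kernel is therefore $G$. But its value at $x$ is $[E:xEx^{-1}]>1$.
\end{proof}

It is shown in~\cite{Core} that a topologically simple t.d.l.c.~group with a non-trivial contraction group has a smallest non-trivial normal subgroup, and that this subgroup is abstractly simple. By Theorem~\ref{thm:simple}, that applies to every group in $\Sclass$ that is not locally pro-$p$.

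The same arguments give a counterpart, for infinite stabilisers, of the theorem of Thompson quoted in the introduction.

\begin{corollary}
\label{cor:primitive}
Let $G$ be a closed primitive permutation group in which all orbits of the point stabiliser $G_\alpha$ are finite. Then either $G_\alpha$ has an open pro-$p$ subgroup for some $p$, or there is $x\in G$ such that the $G_\alpha$-orbit of $x^n.\alpha$ has at least $2^n$ points for every $n\geq1$.
\end{corollary}
\begin{proof}
The group $U=G_\alpha$ is a compact open maximal subgroup with trivial core. In particular $G$ is compactly generated. Suppose that $U$ is non-trivial and has finite height. Then it contains a non-trivial locally normal subgroup that is pro-$p$ or finite. Some conjugate of this subgroup does not lie in $U$, and so generates $G$ together with $U$. By Lemma~\ref{lem:generate}, $U$ has an open pro-$p$ subgroup, which may be trivial.

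If $U$ has infinite height, let $x$ be as in Theorem~\ref{thm:alternative}.\ref{a:lower}. The orbit of $x^n.\alpha$ has $[U:U\cap x^nUx^{-n}]\geq s(x^{-n})=s(x^{-1})^n$ points.
\end{proof}

Lemma~\ref{lem:finite} is empty when $N$ is a $p$-group, and so the method gives nothing in the case that remains.

\begin{question}
Is there a locally pro-$p$ group in $\Sclass$ that is uniscalar?
\end{question}

\section{End stabilisers in doubly transitive groups}
\label{sec:ends}

Let $G\leq\Isom(T_{q+1})$ be closed and $2$-transitive on the boundary, and fix an end $\omega$. The notation is that of~\cite{Scale}: $\vtx{v}^+$ is the neighbour of $\vtx{v}$ in the direction of $\omega$, and $T_\vtx{v}$ is the rooted tree formed by $\vtx{v}$ and its descendants. Let $\widehat{P}_\vtx{v}$ be the group induced on $T_\vtx{v}$ by $G_\omega\cap G_\vtx{v}$, and let $\rist(\vtx{v})$ be the subgroup of $G$ that fixes every vertex outside $T_\vtx{v}$. Each $G_\vtx{v}$ is transitive on the neighbours of $\vtx{v}$, and vertices at even distance lie in the same $G_\omega$-orbit, see \cite[\S5]{Scale}.

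Question~5.4 of~\cite{Scale} asks whether $\widehat{P}_\vtx{v}$ can be the closure of the Grigorchuk group or of a Gupta-Sidki group. Reid~\cite{Reid} restricts the local actions of end stabilisers, but the obstructions found here lie further down the tree. They come from viewing one automorphism from two different ends.

\begin{numba}
\label{num:groups}
In each of the following cases, $\Gamma$ is a closed self-replicating group acting on the rooted tree $T_{q,q}$, and $K$ is an open normal subgroup. The facts quoted are proved in the references for the dense finitely generated groups. They pass to the closures because $K$ contains a level stabiliser.

\emph{The Grigorchuk group.} Here $q=2$, and $\Gamma$ is topologically generated by the swap $a$ at the root and by $b=(a,c)$, $c=(a,d)$ and $d=(1,b)$. Let $K$ be the closed normal subgroup generated by $(ab)^2=(ca,ac)$. Then $K=\langle(ab)^2\rangle(K\times K)$, and the rigid stabiliser of each level $n\geq2$ is $K\times\dots\times K$, see~\cite{BG} and \cite[Chapter~VIII]{dlH}.

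\emph{The Gupta-Sidki groups.} Here $q=p$ is an odd prime, and $\Gamma$ is topologically generated by the $p$-cycle $a$ at the root and by $t=(a,a^{-1},1,\dots,1,t)$. Let $K$ be the closed commutator subgroup. Then $\Gamma/K\cong C_p\times C_p$, the stabiliser of level~$1$ is $\langle t\rangle K$, and $K\times\dots\times K\leq K$, see~\cite{GS,FZ}. Let $t_i$, $i\in\mathbb{Z}/p\mathbb{Z}$, be the $\langle a\rangle$-conjugate of $t$ whose section at $i$ is $t$. An element fixing level~$1$ is congruent modulo $K\times\dots\times K$ to a product $\prod_it_i^{n_i}$, and its section at $j$ is then
\begin{equation}
\label{eq:GS}
t^{n_j}a^{n_{j-1}-n_{j-2}}\pmod{K}.
\end{equation}
If all sections but one lie in $K$, then~\eqref{eq:GS} forces every $n_i$ to vanish modulo $p$. Hence the rigid stabiliser of each level $n\geq1$ is $K\times\dots\times K$.

In both cases, then, an automorphism supported below a vertex of level at least $2$ belongs to $\Gamma$ if and only if its section at that vertex belongs to $K$.
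\end{numba}

\begin{lemma}
\label{lem:rist}
Suppose that $\widehat{P}_\vtx{v}$ corresponds to $\Gamma$ under some isomorphism $T_\vtx{v}\to T_{q,q}$. Then $T_{\vtx{v}^+}$ may be identified with $T_{q,q}$ in such a way that, for each of its vertices $\vtx{u}$, the sections at $\vtx{u}$ identify $\widehat{P}_\vtx{u}$ with $\Gamma$ and $\rist(\vtx{u})$ with $K$.
\end{lemma}
\begin{proof}
The hypothesis holds at every ancestor $\vtx{w}$ of $\vtx{v}$ at even distance. Since $\Gamma$ is self-replicating, an identification of $\widehat{P}_\vtx{w}$ with $\Gamma$ identifies $\widehat{P}_\vtx{u}$ with $\Gamma$ for all $\vtx{u}$ in $T_\vtx{w}$.

Let $A(\vtx{w},\vtx{u})$ be the group of elements of $\widehat{P}_\vtx{w}$ supported in $T_\vtx{u}$, regarded as a subgroup of $\widehat{P}_\vtx{u}$. These groups decrease as $\vtx{w}\to\omega$, and their intersection is $\rist(\vtx{u})$ because $G$ is closed. If $\vtx{w}$ is at distance at least $2$ from $\vtx{u}$, then $A(\vtx{w},\vtx{u})$ is identified with $K$, and so has index $[\Gamma:K]$ in $\widehat{P}_\vtx{u}$. Hence $A(\vtx{w},\vtx{u})=\rist(\vtx{u})$ for all such $\vtx{w}$. Now use the identification made at the ancestor at distance $4$ from $\vtx{v}$.
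\end{proof}

\begin{theorem}
\label{thm:ends}
Let $G\leq\Isom(T_{q+1})$ be closed and $2$-transitive on the boundary. Then $\widehat{P}_\vtx{v}$ is not the closure of the Grigorchuk group or of a Gupta-Sidki group.
\end{theorem}
\begin{proof}
Suppose otherwise, and make the identification of Lemma~\ref{lem:rist}. Choose $g\in G_\vtx{v}$ with $g.\vtx{v}^+=\vtx{v}0$. Then $g$ carries the complement of $T_\vtx{v}$ onto $T_{\vtx{v}0}$.

\emph{The Grigorchuk group.} The group $K$ fixes level~$1$, and its sections there lie in $\langle ca\rangle K$. On level~$2$, the element $ca$ acts as a $4$-cycle and $K$ acts through the square of that cycle. Hence no section of $K$ at level~$1$ acts on level~$2$ as a transposition.

Lift $d=(1,b)$ to $\tilde{d}\in G_\omega\cap G_\vtx{v}$. This element fixes $T_{\vtx{v}0}$ pointwise, and so $g^{-1}\tilde{d}g$ belongs to $\rist(\vtx{v})=K$. Its section at the child $g^{-1}.\vtx{v}1$ of $\vtx{v}$ is conjugate to $b$ in the automorphism group of the rooted tree. But $b=(a,c)$ acts on level~$2$ as a transposition, a contradiction.

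\emph{The Gupta-Sidki groups.} The product $\prod_it_i^{n_i}$ lies in $K$ exactly when $\sum_in_i\equiv0\pmod{p}$. Three facts now follow from~\eqref{eq:GS}.
\begin{itemize}
\item[(a)] The element $z=t_0t_1\cdots t_{p-1}$ lies in $K$ and fixes level~$2$, and none of its sections at level~$1$ lies in $K$.
\item[(b)] If an element of $\Gamma$ fixes level~$2$ and one of its sections at level~$1$ lies in $K$, then they all do. For the $n_i$ must all be congruent.
\item[(c)] The sections of $K$ at each vertex of level~$1$ exhaust $\Gamma$. Hence $K$ is transitive on the ends below that vertex.
\end{itemize}
Regard $z$ as an element of $\rist(\vtx{v})$ and put $z'=gzg^{-1}$. Then $z'$ fixes $T_{\vtx{v}0}$ and the ball of radius $2$ about $\vtx{v}$ pointwise. The vertex $\vtx{u}=g^{-1}.\vtx{v}1$ is a child of $\vtx{v}$, and $g\rist(\vtx{u})g^{-1}=\rist(\vtx{v}1)$. By~(a), the section of $z'$ at $\vtx{v}1$ therefore does not lie in $K$.

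The pointwise stabiliser of $T_\vtx{v}$ in $G$ is conjugate under $G_{\vtx{v}^+}$ to $\rist(\vtx{v}^+)$. By~(c) it is transitive on the ends reached from $\vtx{v}$ through $\vtx{v}^{++}$. Both $\omega$ and $z'.\omega$ are such ends, and so there is $r\in G$ that fixes $T_\vtx{v}$ pointwise and has $rz'.\omega=\omega$. Thus the restriction of $z'$ to $T_\vtx{v}$ belongs to $\widehat{P}_\vtx{v}=\Gamma$. It fixes level~$2$, its section at $0$ is trivial, and its section at $1$ is outside $K$. This contradicts~(b).
\end{proof}

\end{document}
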